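\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{re}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\bB}{\mathbf B}
\newcommand{\n}{\mathbf n}
\newcommand{\sL}{\mathsf L}
\newcommand{\sH}{\mathsf H}
\newcommand{\se}{\mathsf e}
\newcommand{\hP}{\widehat\Phi}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Orbital stability of well separated monopoles]{Orbital stability of well separated monopoles in the Yang--Mills--Higgs equations}
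\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $SU(2)$ Yang--Mills--Higgs equations on Minkowski space are the basic relativistic model of magnetic monopoles. We prove that a sum of $k$ well separated monopoles and antimonopoles, travelling along disjoint lines with distinct velocities, is orbitally stable in the energy space for all positive times. The Higgs coupling and the subluminal velocities are arbitrary, and the perturbation needs no symmetry or decay. The monopoles are the energy minimizers of charge $\pm1$, which at zero coupling are the BPS monopoles. The main obstacle is that the pressure of the field has no sign. We show that, after averaging and removal of a free wave, it is nonnegative up to a small error outside a few balls. A sup-convolution of the stress potential then eliminates these balls and gives an almost monotone localized momentum.
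\end{abstract}

\maketitle

\section{Introduction}

Magnetic monopoles entered field theory in 1931, when Dirac \cite{Di} introduced them as point singularities. In 1974, 't~Hooft \cite{tH} and Polyakov \cite{Po} found that an $SU(2)$ gauge field coupled to a Higgs field carries smooth monopoles of finite energy. For a massless Higgs field, Prasad and Sommerfield \cite{PS} gave an explicit solution, and Bogomolny \cite{Bo} showed that it minimizes the energy in its topological class. It is now called the BPS monopole. A rich static theory followed; see \cite{JT,Do}, and the introduction of \cite{CFL} for a massive Higgs field. Manton \cite{Ma} proposed that slow BPS monopoles follow geodesics in the space of static solutions, and Atiyah and Hitchin \cite{AH} used this to describe their scattering. In this picture, monopoles that have moved apart go on forever as individual particles.

To justify such a picture one needs a stability theorem for the field equations. Stuart \cite{St} proved Manton's approximation for slow BPS monopoles, on time intervals of the order of the inverse speed. For infinite times, Martel, Merle and Tsai established the stability of sums of solitons for generalized KdV equations \cite{MMT} and for some Schr\"odinger equations \cite{MMT2}. They combined local energy bounds with almost monotone localized conservation laws, and we adopt this general scheme. Among Lorentz invariant models, there are conditional stability theorems for Klein--Gordon multi-solitons by Yuan \cite{Yu} and by Chen and Jendrej \cite{CJ}. In gauge theory, L\"uhrmann, Palacios, Pusateri, Schlag and Shahshahani \cite{LPPSS} recently proved asymptotic stability of one self-dual vortex under equivariant perturbations. We know of no published result on the stability of two or more moving monopoles for all time.

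We consider the Yang--Mills--Higgs equations on $\R^{1+3}$ with metric $g=\mathrm{diag}(-1,1,1,1)$. Identify $\mathfrak{su}(2)$ with $\R^3$, the bracket being the cross product. For a connection $A$ and an $\mathfrak{su}(2)$-valued Higgs field $\Phi$, put $D_\mu=\partial_\mu+[A_\mu,\cdot\,]$ and
\[
F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu+[A_\mu,A_\nu],\qquad Z_\mu=D_\mu\Phi,\qquad \vartheta=\tfrac\lambda2(|\Phi|^2-1),
\]
where $\lambda\ge0$ is the Higgs coupling. The equations are
\begin{equation}\label{YMH}
D^\mu F_{\mu\nu}=[\Phi,Z_\nu],\qquad D^\mu Z_\mu=\lambda\vartheta\Phi,
\end{equation}
and they come with the identities
\begin{equation}\label{Bianchi}
D_{[\sigma}F_{\mu\nu]}=0,\qquad D_\mu Z_\nu-D_\nu Z_\mu=[F_{\mu\nu},\Phi],\qquad \partial_\mu\vartheta=\lambda\langle\Phi,Z_\mu\rangle .
\end{equation}
The stress-energy tensor
\[
T_{\mu\nu}=\langle F_{\mu\sigma},F_\nu{}^\sigma\rangle+\langle Z_\mu,Z_\nu\rangle-g_{\mu\nu}\Big(\tfrac14\langle F_{\sigma\rho},F^{\sigma\rho}\rangle+\tfrac12\langle Z_\sigma,Z^\sigma\rangle+\tfrac12\vartheta^2\Big)
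\]
is divergence free. It is a quadratic form in $\Psi=((F_{\mu\nu})_{\mu<\nu},Z_\mu,\vartheta)$. The energy density $e=T^{00}=\frac12|\Psi|^2$ and the momentum density $p=(T^{0i})$ satisfy $|p|\le e$. With $\bB_i=\frac12\epsilon_{ijl}F_{jl}$ and $b=\langle\bB_i,Z_i\rangle$, the energy, momentum and magnetic charge are
\[
E=\int e\,dx,\qquad P=\int p\,dx,\qquad N=\frac1{4\pi}\int b\,dx .
\]
A \emph{state} is a collection $U=(A_i,\Phi,F_{0i},Z_0)$ on $\R^3$ with $A,\Phi\in H^1_{\rm loc}$, $\Psi\in L^2$ and $|\Phi|-1\in L^6$. It is \emph{static} if $F_{0i}=Z_0=0$. By Groisser's theorem \cite{Gro}, $N$ is an integer for every state. A \emph{solution} means a smooth solution of \eqref{YMH} on $\R^{1+3}$ whose Cauchy data $U(t)$ are states.

We first describe the monopoles. Let $M=\inf\{E(U):U\text{ static},\ N(U)=1\}$. The map $\Phi\mapsto-\Phi$ reverses the charge. A \emph{ground state} is a static state with $N=\pm1$ and $E=M$.

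\begin{prop}[Ground states]\label{ground}
For every $\lambda\ge0$ we have $4\pi\le M<12\pi$. Every sequence of static states with $N=1$ and $E\to M$ has a subsequence which, after translations and gauge transformations, converges to a ground state. Here $(A,\Phi)$ converges in $L^4_{\rm loc}$ and $\Psi$ converges in $L^2$.
\end{prop}

For $\lambda=0$ we have $M=4\pi$, and the ground states solve $\bB=\pm Z$. Up to translation, gauge and the sign of $\Phi$, the only one is the BPS monopole \cite{Do,AH}.

By Proposition \ref{ground}, there is $\varrho_0$ such that every ground state has a translate with at least two thirds of its energy in $B_{\varrho_0}$. Call such translates \emph{centered}. They form a compact set modulo gauge. For $|v|<1$ let $\gamma(v)=(1-|v|^2)^{-1/2}$, and let $\Gamma_v$ be the linear map of $\R^3$ that stretches the direction of $v$ by $\gamma(v)$. Pulling back a ground state by $(t,x)\mapsto\Gamma_v(x-tv)$ gives a monopole with velocity $v$. We denote by $\cG(\sigma,v)$ the set of Cauchy data at $t=0$ so obtained from the centered ground states of charge $\sigma$, in all gauges.

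Fix charges $\sigma_1,\dots,\sigma_k\in\{\pm1\}$ and velocities $v_1,\dots,v_k$. For $a=(a_1,\dots,a_k)\in(\R^3)^k$, we write $U\in\cU(\e,a)$ if $|E(U)-M\sum_j\gamma(v_j)|\le\e$ and if, for each $j$, some $Q_j\in\cG(\sigma_j,v_j)$ satisfies
\[
\big\|(A,\Phi)(a_j+\cdot)-(A,\Phi)_{Q_j}\big\|_{L^4(B_{1/\e})}+\big\|\Psi(a_j+\cdot)-\Psi_{Q_j}\big\|_{L^2(B_{1/\e})}\le\e .
\]
This notion is gauge invariant. It says that $U$ is close to a moving monopole near each $a_j$ and has little energy elsewhere. Our main result is the following.

\begin{theorem}[Orbital stability of $k$ monopoles]\label{main}
Let $\lambda\ge0$ and $\sigma_1,\dots,\sigma_k\in\{\pm1\}$. Let $v_1,\dots,v_k$ be distinct with $|v_j|<1$, and let $x_1,\dots,x_k\in\R^3$ satisfy $x_i+sv_i\ne x_j+sv_j$ for all $s\ge0$ and $i\neq j$. For every $\e>0$ there is $\delta>0$ with the following property. If $L\ge1/\delta$ and a solution of \eqref{YMH} satisfies
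\[
U(0)\in\cU(\delta,a^0),\qquad |a^0_j-Lx_j|\le\delta L\quad(1\le j\le k),
\]
then for every $t\ge0$ there are points $a_j(t)$ such that
\begin{equation}\label{concl}
U(t)\in\cU(\e,a(t)),\qquad |a_j(t)-Lx_j-tv_j|\le\e(L+t)\quad(1\le j\le k).
\end{equation}
\end{theorem}

\begin{re}
Data satisfying the hypotheses and the Gauss law exist for every $\delta$ once $L$ is large (Proposition \ref{data}). The monopoles may first approach and pass one another. If the lines are disjoint for all $s\in\R$, time reversal gives \eqref{concl} for all $t\in\R$, with $L+|t|$ on the right.
\end{re}

\begin{re}
For $\lambda=0$ the $Q_j$ are boosted BPS monopoles. For $\lambda>0$ stability is relative to the compact set of minimizers, as in \cite{CL}. We neither use nor prove that these are spherically symmetric. No spectral assumption is made.
\end{re}

The proof has three parts. First, the topological charge forces each monopole to have energy at least $M$ in every Lorentz frame. This gives a coercive localized energy, which controls times of order $L$. Second, and this is the main step, we prove that the momentum beyond a uniformly moving wall, measured in the frame of the wall, is almost increasing. Its time derivative is the pressure on the wall. That pressure has no sign: field lines are under tension, and the long range forces between massive waves can be attractive. The trivial bound on the loss is $C/t$, which is not integrable. We gain a power of $t$ by using compensated compactness \cite{Ta} where the energy density is low, and a sup-convolution, in the spirit of \cite{Je,ALL}, where it is high. Third, an average over all walls produces a single functional adapted to every velocity. The use of convex functions of $x/t$ here goes back to $N$-body scattering theory \cite{Gr,De}.

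Section 2 collects the basic estimates and treats the ground states. Section 3 states four lemmas and derives Theorem \ref{main} from them. They are proved in Section 4.

\medskip
\noindent{\bf Notation.} Constants $C$ may depend on $\lambda$, on an upper bound for the energy, and on fixed data such as the $v_j$ and $x_j$. We write $B(x,r)$ for a ball and $B_r=B(0,r)$. The smooth cutoff $\chi_\varrho=\chi_1(\cdot/\varrho)$ takes values in $[0,1]$, equals $1$ on $B_\varrho$ and is supported in $B_{2\varrho}$. The standard basis of $\R^3$ is $\se_1,\se_2,\se_3$, and superscripts $1,2,3$ on $A,F,Z,\bB,\varphi$ denote Lie algebra components. Norms $|\cdot|$ are Euclidean, and $\|\cdot\|_q$ is the $L^q$ norm.

\section{Well-posedness and \emph{a priori} estimates}

\subsection{Well-posedness}
Smooth states satisfying the Gauss law $D_iF_{0i}+[\Phi,Z_0]=0$ evolve into global smooth solutions. This is the theorem of Eardley and Moncrief \cite{EM}, whose estimates are local in light cones; see \cite{BO} for monopole boundary conditions. Since $|p|\le e$, a solution conserves $E$ and $P$, and for every Borel set $\Omega\subset\R^3$,
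\begin{equation}\label{speed}
\int_\Omega e(t)\,dx\le\int_{\Omega+B_{|t-t'|}}e(t')\,dx .
\end{equation}
The inequality $|\partial_\mu|\Phi||\le|Z_\mu|$ shows that the condition $|\Phi|-1\in L^6$ propagates, and by Sobolev's inequality $\||\Phi|-1\|_6\le CE^{1/2}$. For every state,
\begin{equation}\label{charge}
b=\dv\langle\bB,\Phi\rangle,\qquad |b|\le e .
\end{equation}
For a solution, the spacetime form $\langle F\wedge Z\rangle=d\langle F,\Phi\rangle$ is closed. Hence $\partial_tb=\dv\mathbf j$ with $|\mathbf j|\le Ce$.

We use two theorems of Uhlenbeck \cite{Uh}; see also \cite{We}.
\begin{itemize}
\item[(U1)] A sequence of $H^1_{\rm loc}$ connections on $\R^3$ with curvature bounded in $L^2$ has a subsequence that converges weakly in $H^1_{\rm loc}$ after gauge transformations.
\item[(U2)] A connection on the unit ball of $\R^d$, of class $H^1$ if $d=3$ and smooth if $d=4$, with $\|F\|_2$ below an absolute constant, has a gauge in which $\|A\|_{H^1}\le C\|F\|_2$.
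\end{itemize}
By (U1) and $\nabla\Phi=Z-[A,\Phi]$, any sequence of states with bounded energy has a subsequence along which, after gauge transformations, $(A,\Phi)$ converges weakly in $H^1_{\rm loc}$ and $\Psi$ converges weakly in $L^2$. The limit is a state, which we call a \emph{weak limit}. By \eqref{charge} and Rellich's theorem, $b$ converges to the charge density of the limit in the sense of distributions.

\subsection{\emph{A priori} estimates}
Fix a smooth rotation equivariant map $\varpi:\R^3\to\R^3$ with $|\varpi|\le1$ and $\varpi(y)=y/|y|$ for $|y|\ge\frac14$. Set $\hP=\varpi(\Phi)$. Then $\hP$ is parallel to $\Phi$, and
\[
|D_\mu\hP|\le C|Z_\mu|,\qquad |\Phi-\hP|\le C\big||\Phi|-1\big| .
\]

\begin{lemma}[Small energy gauge]\label{gauge}
Consider a static state on $\R^3$, or a solution on $\R^4=\R^{1+3}$. Let $B$ be a Euclidean ball of radius $r$, large in terms of the energy, with $\eta:=\|\Psi\|_{L^2(B)}\le r^{-4}$. Then there are a gauge on $B$ and a constant $m\in[\frac12,2]$ such that $\varphi=\Phi-m\se_3$ satisfies
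\[
\|(A,\varphi)\|_{H^1(B)}+\|(A,\varphi)\|_{L^4(B)}\le Cr^3\eta .
\]
\end{lemma}

\begin{proof}
By (U2) and scaling, $\|A\|_{H^1(B)}\le Cr\eta$. The constant of the embedding $H^1(B)\subset L^4(B)$ is uniform for $r\ge1$. The $L^6$ bound on $|\Phi|-1$ gives $\|\Phi\|_{L^4(B)}\le Cr$, so $\|\nabla\Phi\|_{L^2(B)}\le Cr^2\eta$. By Poincar\'e's inequality, $\Phi$ is within $Cr^3\eta$ of its mean in $H^1(B)$. The mean of $||\Phi|-1|$ is at most $Cr^{-1/2}$, so the mean of $\Phi$ has length $m\in[\frac12,2]$. A constant gauge transformation rotates it to $m\se_3$.
\end{proof}

\subsection{Positivity of a quadratic form}
It is convenient to regard a mass as a frequency in a fifth, spacelike direction. On complex $l$-forms on $\R^{1+4}$, $l\in\{1,2\}$, let $g$ also denote the bilinear product induced by the Minkowski metric. For a real vector $\n$ put
\[
q_\n(\cF)=g(\iota_\n\cF,\iota_\n\overline\cF)-\tfrac12g(\n,\n)\,g(\cF,\overline\cF).
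\]

\begin{lemma}\label{algebra}
If $|\n|\le2$ and $\xi\ne0$ is a real covector with metric dual $\xi^\sharp$, then
\[
q_\n(\cF)\ge-C|\cF|\,\frac{|\xi\wedge\cF|+|\iota_{\xi^\sharp}\cF|}{|\xi|}.
\]
\end{lemma}

\begin{proof}
Normalize $|\xi|=|\cF|=1$ and let $\eta$ be the numerator. Let $\xi^*$ be the Euclidean dual of $\xi$, and put $\alpha=\iota_{\xi^*}\cF$. Then $\iota_{\xi^*}\alpha=0$, and $\cF=\xi\wedge\alpha+\iota_{\xi^*}(\xi\wedge\cF)=\xi\wedge\alpha+O(\eta)$. Therefore
\[
g(\xi,\xi)\alpha-\xi\wedge\iota_{\xi^\sharp}\alpha=O(\eta).
\]
Contracting with $\xi^*$ gives $\iota_{\xi^\sharp}\alpha=O(\eta)$, and then $g(\xi,\xi)\alpha=O(\eta)$. Expanding $q_\n(\xi\wedge\alpha)$, we obtain
\[
q_\n(\cF)=\xi(\n)^2g(\alpha,\overline\alpha)+O(\eta).
\]
If $l=1$, then $\alpha$ is a scalar and we are done. If $l=2$, the identity $\xi^*-\xi^\sharp=2\xi_0\partial_0$ gives $\xi_0\alpha_0=O(\eta)$. Since $1=g(\xi,\xi)+2\xi_0^2$, it follows that $\alpha_0=O(\eta)$. Thus $g(\alpha,\overline\alpha)\ge-C\eta$.
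\end{proof}

For a function $\cF$ on $\R^{1+3}$ with values in such forms, let $\cP_\varkappa\cF$ be the pair consisting of its exterior derivative and its divergence, computed with the rule $\partial_4=i\varkappa$. The symbol of $\cP_\varkappa$ is $i(\xi\wedge\cdot\,,\iota_{\xi^\sharp})$ with $\xi_4=\varkappa$. By Lemma \ref{algebra} and Plancherel's theorem, for $u\in L^2(\R^4)$,
\begin{equation}\label{CC}
\int q_\n(u)\ge-C_\varkappa\|u\|_2\|\cP_\varkappa u\|_{H^{-1}}\quad(\varkappa>0),\qquad
\int q_\n(u)\ge-C\|u\|_2\|\cP_0u\|_{\dot H^{-1}} .
\end{equation}
The constant $C_\varkappa$ is uniform for $\varkappa$ bounded away from zero.

\subsection{Ground states}

\begin{proof}[Proof of Proposition \ref{ground}]
We use concentration-compactness \cite{Li}. The lower bound on $M$ follows from \eqref{charge}.

\emph{Step 1. The upper bound.} The fields $\Phi=H(|x|)x/|x|$ and $A_i=(1-K(|x|))[\se_i,x]/|x|^2$ have energy
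\[
4\pi\int_0^\infty\Big(K'^2+\frac{(1-K^2)^2}{2r^2}+\frac{r^2H'^2}2+K^2H^2+\frac{\lambda^2r^2}8(H^2-1)^2\Big)dr .
\]
For $K=\exp(-r)$ and $H=\min(r/\eta,1)$ we have $|N|=1$. Letting $\eta\to0$ gives $M\le4\pi(1+2\log2)<12\pi$.

\emph{Step 2. Balls of small energy carry little charge.} Let $\widehat b=\dv\langle\bB,\hP\rangle=\langle\bB_i,D_i\hP\rangle$. Then $|\widehat b|\le Ce$. Also $\int\widehat b=4\pi N$, because
\[
\Big|\int\chi_\varrho(b-\widehat b)\Big|\le\|\nabla\chi_\varrho\|_3\|\bB\|_{L^2(|x|>\varrho)}\|\Phi-\hP\|_6\to0\qquad(\varrho\to\infty).
\]
Let $B$ be a ball of large radius $r$ with $\eta=\|\Psi\|_{L^2(B)}\le r^{-9}$. We claim that
\begin{equation}\label{novanish}
\Big|\int\chi\widehat b\,\Big|\le C\eta^2/r\qquad\text{whenever }\chi\in C_c^\infty(B),\ |\nabla\chi|\le C/r .
\end{equation}
Use the gauge of Lemma \ref{gauge}, where $\hP=\se_3+m^{-1}(\varphi^1\se_1+\varphi^2\se_2)+O(|\varphi|^2)$. Write $\equiv$ for equality up to a curl and a term of $L^1(B)$ norm at most $C(r^3\eta)^3\le C\eta^2$. Then
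\begin{align*}
\langle\bB,\hP\rangle&\equiv A^1\times A^2+m^{-1}(\varphi^1\curl A^1+\varphi^2\curl A^2)\\
&\equiv m^{-2}(\nabla\varphi^1+mA^2)\times(\nabla\varphi^2-mA^1)\equiv m^{-2}Z^1\times Z^2 .
\end{align*}
Integrating against $\nabla\chi$ gives \eqref{novanish}.

\emph{Step 3. A profile with nonzero charge.} Let $U_n$ be a minimizing sequence. Fix a large $r$, and take a partition of unity with gradients at most $C/r$, subordinate to balls of radius $r$ with bounded overlap. The number of these balls with $\|\Psi_n\|_{L^2(B)}>r^{-9}$ is bounded in $n$. Along a subsequence they stay at bounded distance from finitely many points $y_n^i$ whose mutual distances diverge. We may assume that each $U_n(y^i_n+\cdot)$ has a weak limit $U^i$. For large $\varrho$ and $n$, the function $\theta_n=1-\sum_i\chi_\varrho(\cdot-y_n^i)$ vanishes on these balls. Summing \eqref{novanish} over the other balls gives $|\int\theta_n\widehat b_n|\le C/r$. Like $b$, the density $\widehat b$ passes to weak limits in distributions. Letting $n\to\infty$ and then $\varrho\to\infty$, we find $|1-\sum_iN(U^i)|\le C/r<1$. So some $U^i$ has charge $N'\neq0$.

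\emph{Step 4. Convergence.} Translate so that $y^i_n=0$. By \eqref{charge},
\[
E(U_n)\ge\int\chi_\varrho e_n+\Big|4\pi-\int\chi_\varrho b_n\Big| .
\]
Hence $M\ge E(U^i)+4\pi|1-N'|\ge4\pi(|N'|+|1-N'|)$. Since $M<12\pi$ and $N'\ne0$, we get $N'=1$ and $E(U^i)=M$. Convergence of the norms makes the convergence of $\Psi_n$ strong.
\end{proof}

\begin{lemma}[Energy in a moving frame]\label{frame}
Let $|w|<1$, and let $U$ be a state of charge $\sigma=\pm1$. Then
\[
E_w(U):=\gamma(w)\big(E(U)-w\cdot P(U)\big)\ge M,
\]
with equality exactly when $U$ is a translate of an element of $\cG(\sigma,w)$. Elements of $\cG(\sigma,v)$ have $E=M\gamma(v)$ and $P=M\gamma(v)v$.
\end{lemma}

\begin{proof}
Let $U^w$ be the static state obtained by pulling back $(A,\Phi)$ by $\Gamma_w^{-1}$. It has charge $\sigma$. The metric $\Gamma_w^*\delta$ has inverse $\delta^{ij}-w^iw^j$ and volume element $\gamma(w)\,dx$. Completing squares therefore gives
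\[
E_w(U)=E(U^w)+\frac{\gamma(w)}2\int\Big(\sum_j|F_{0j}+w^iF_{ij}|^2+|Z_0+w^iZ_i|^2\Big)dx .
\]
This proves the first assertion. If $Q\in\cG(\sigma,v)$, the function $w\mapsto E_w(Q)$ attains its minimum $M$ at $w=v$. Its gradient vanishes there, which gives the values of $P$ and $E$.
\end{proof}

The next proposition is not used later. It shows that Theorem \ref{main} is not vacuous.

\begin{prop}[Admissible data]\label{data}
For every $\delta>0$ and all large $L$, the set $\cU(\delta,(Lx_j)_j)$ contains smooth states satisfying the Gauss law.
\end{prop}

\begin{proof}
Take $Q_j\in\cG(\sigma_j,v_j)$. Being a boosted finite energy critical point, $Q_j$ is smooth in a suitable gauge, has bounded $Z$, and has $|\Phi|\to1$ at infinity \cite[Chapters IV and V]{JT}. Below, $o(1)$ refers to $L\to\infty$ followed by $\varrho\to\infty$. Replace $(A,\Phi)$ by
\[
\big(A-(1-\chi_\varrho)[\hP,D\hP],\ \chi_\varrho\Phi+(1-\chi_\varrho)\hP\big).
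\]
The spatial field strengths change only in $|x|\ge\varrho$, by at most $C(|\Psi|+|\nabla\chi_\varrho|\,||\Phi|-1|)$. This is $o(1)$ in $L^2$. Outside $B_{2\varrho}$ the new Higgs field is parallel and of unit length. There the pair amounts to a unitary connection on the complex line bundle $\Phi^\perp$, with curvature $o(1)$ in $L^2$.

Translate the $j$th pair to $Lx_j$ and take the tensor product of the $k$ line bundles. On $B(Lx_j,4\varrho)$, the other factors have connection forms that tend to zero in $H^1$ as $L\to\infty$, in a suitable trivialization. Cut these forms off so that they vanish on $B(Lx_j,3\varrho)$, and fill in the ball with the $j$th pair. This gives a smooth pair on a bundle over $\R^3$, which is necessarily trivial.

Let $\Xi=(F_{0i},Z_0)$ be the sum of the translated time components of the $Q_j$, each multiplied by $\chi_{\varrho/2}$. The Gauss law means orthogonality in $L^2$ to all pairs $(D_i\alpha,[\Phi,\alpha])$ with $\alpha\in C_c^\infty$. Each $Q_j$ satisfies it, and $\|\alpha\|_6\le C\|D\alpha\|_2$. So the product of $\Xi$ with such a pair is at most $o(1)\|D\alpha\|_2$. The projection of $\Xi$ on the closure of these pairs is thus $o(1)$ in $L^2$, and it is smooth by elliptic regularity. Subtracting it gives the required data.
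\end{proof}

\section{Decomposition and properties of solutions near $k$ monopoles}\label{s3}

Write $\bar a_j(t)=Lx_j+tv_j$. By the hypotheses of Theorem \ref{main}, there is $d_0>0$ such that
\[
|\bar a_i(t)-\bar a_j(t)|\ge8d_0(L+t)\qquad(t\ge0,\ i\ne j).
\]
Fix $r_0$ with $\max_j|v_j|<r_0<1$. It suffices to treat
\[
\e<\min\{\e_0,\,d_0,\,r_0-\max_j|v_j|\},
\]
where $\e_0$ comes from Lemma \ref{trap}.

In this section $a_n=(a_{n,j})$ always denotes $k$-tuples whose mutual distances tend to infinity. A sequence of states $U_n$ \emph{decomposes at $a_n$ with velocities $w_j$} if $U_n\in\cU(\e_n,a_n)$ with $\e_n\to0$, where $\cU$ is defined with $w_j$ in place of $v_j$. For a bounded field $X=(X^0,\vec X)$ on $\R^3$ put
\[
J(U,X)=\int(X^0e-\vec X\cdot p)\,dx .
\]
Suppose that $U_n$ decomposes in this way. Since each $\cG(\sigma_j,w_j)$ is compact modulo gauge, the energy outside the balls $B(a_{n,j},\varrho)$ tends to zero as $n\to\infty$ and then $\varrho\to\infty$. Let $X_n$ be uniformly bounded, with $X_n(a_{n,j}+\cdot)$ tending locally uniformly to a constant $X_j$. Then Lemma \ref{frame} gives
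\begin{equation}\label{test}
J(U_n,X_n)\to M\sum_j\gamma(w_j)\,(X_j^0-\vec X_j\cdot w_j).
\end{equation}

\begin{lemma}[Persistence of the charges]\label{trap}
There is $\e_0>0$ with the following property. If solutions $U_n$ satisfy $U_n(s_n')\in\cU(\e_0,a_n)$ and $|s_n-s'_n|\le2$, then every weak limit of $U_n(s_n,a_{n,j}+\cdot)$ has charge $\sigma_j$.
\end{lemma}

\begin{lemma}[Positivity]\label{pos}
Let $U_n$ be states of bounded energy such that every weak limit of $U_n(a_{n,j}+\cdot)$ has charge $\sigma_j$. Let $X_n$ be uniformly bounded, with $X_n^0-|\vec X_n|\ge c_0>0$ and $X_n(a_{n,j}+\cdot)\to\gamma(w_j)(1,w_j)$ locally uniformly.
\begin{enumerate}
\item If $r_n\to\infty$, the energy of $U_n$ outside $\bigcup_jB(a_{n,j},r_n)$ is at most $c_0^{-1}(J(U_n,X_n)-kM)+o(1)$.
\item If $\limsup J(U_n,X_n)\le kM$, then a subsequence decomposes with velocities $w_j$, at points within bounded distance of $a_{n,j}$.
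\end{enumerate}
\end{lemma}

Call $\phi\in C^\infty(\R)$ \emph{admissible} if it is convex and $\phi''$ is compactly supported in $(-1,1)$. For such $\phi$, $\omega\in S^2$ and $t>0$, define the localized momentum
\[
I_{\omega,\phi}(t)=\int\big[\phi(c)\,e+\phi'(c)(\omega\cdot p-ce)\big]dx,\qquad c=\frac{\omega\cdot x}t .
\]
The next lemma holds for all solutions, whether or not they are close to monopoles.

\begin{lemma}[Monotonicity]\label{mono}
Let $\phi$ be admissible, $E_*>0$ and $\beta=1/4000$. There are $C$ and $\tau_*$ such that every solution with $E\le E_*$ satisfies
\[
I_{\omega,\phi}(t)\ge I_{\omega,\phi}(\tau_0)-C\tau_0^{-\beta}-C\int_{\R^3\setminus\Omega_0}e(\tau_0)\,dx
\]
for all $\omega\in S^2$, all $t\ge\tau_0\ge\tau_*$, and all Borel sets $\Omega_0$ of measure at most $\tau_0^2$.
\end{lemma}

Suppose now that Theorem \ref{main} fails. Then there are $\delta_n\to0$, $L_n\ge1/\delta_n$ and solutions $U_n$ satisfying its hypotheses, for which \eqref{concl} fails at some time. For large $n$ it holds at $t=0$. Choose a time $t_n$ at which it fails, within distance $1$ of the infimum of such times. Every $t\in[0,t_n]$ is within distance $2$ of a time at which \eqref{concl} holds. Denote the points at that time by $a_{n,j}(t)$, so that
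\begin{equation}\label{boot}
|a_{n,j}(t)-\bar a_j(t)|\le\e(L_n+t)+4\qquad(0\le t\le t_n).
\end{equation}
By Lemma \ref{trap}, the charge hypothesis of Lemma \ref{pos} holds for $U_n(s_n)$ and $a_n(s_n)$, for every choice of $s_n\in[0,t_n]$.

\begin{lemma}[Control for times of order $L$]\label{finite}
In this setting, let $K>0$ and $0\le s_n\le\min(t_n,KL_n)$. Then $U_n(s_n)$ decomposes with velocities $v_j$ at points $\bar a_j(s_n)+o(L_n)$.
\end{lemma}

We now derive a contradiction from these lemmas.

\begin{proof}[Proof of Theorem \ref{main}]
If $t_n/L_n$ were bounded along a subsequence, Lemma \ref{finite} would give \eqref{concl} at $t_n$. So $t_n/L_n\to\infty$. By Lemma \ref{finite} and a diagonal argument, there are $\tau_n\le t_n$ with $\tau_n/L_n\to\infty$ such that $U_n(\tau_n)$ decomposes with velocities $v_j$ at points $\tau_nv_j+o(\tau_n)$. Let $\Omega_0$ be the union of the balls of radius $\tau_n^{1/2}$ about these points. Lemma \ref{mono} gives, for each admissible $\phi$ and uniformly in $\omega$,
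\begin{equation}\label{monon}
I_{\omega,\phi}(t_n)\ge I_{\omega,\phi}(\tau_n)-o(1).
\end{equation}
By \eqref{boot} we may assume that $a_{n,j}(t_n)/t_n\to w_j$, where $|w_j-v_j|\le\e$. In particular $|w_j|<r_0$.

\emph{Step 1. An average over all walls.} Let $\phi_0(c)=1-\frac d{dc}\big(c\sqrt{1-c^2}\big)$. The Taylor series of $\phi_0$ is even with nonnegative coefficients, and $\phi_0''>0$ on $(-1,1)$. With $d\omega$ the uniform probability measure on $S^2$,
\[
\int\phi_0(\omega\cdot v)\,d\omega=\frac1{|v|}\int_0^{|v|}\phi_0(c)\,dc=1-\sqrt{1-|v|^2}\qquad(|v|\le1).
\]
Multiplying $\phi_0''$ by an even cutoff gives an even admissible $\phi_*$ that equals $\phi_0$ on $[-r_0,r_0]$ and is smaller than $\phi_0$ near $\pm1$, with $\phi_*\le\phi_0$ on $(-1,1)$. The radial function $\bar\phi(v)=\int\phi_*(\omega\cdot v)\,d\omega$ is convex on $\R^3$. It equals $1-1/\gamma(v)$ for $|v|\le r_0$, and it equals a constant $1-c_0<1$ on the unit sphere. Put
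\[
X(v)=\big(1-\bar\phi+v\cdot\nabla\bar\phi,\ \nabla\bar\phi\big).
\]
This field is bounded, and $X(v)=\gamma(v)(1,v)$ for $|v|\le r_0$. For every unit vector $\omega$, convexity gives
\[
X^0(v)-\omega\cdot\vec X(v)=1-\big[\bar\phi(v)+\nabla\bar\phi(v)\cdot(\omega-v)\big]\ge1-\bar\phi(\omega)=c_0 .
\]
Moreover,
\[
J\big(U_n(t),X(\cdot/t)\big)=E(U_n)-\int I_{\omega,\phi_*}(t)\,d\omega .
\]
At $t=\tau_n$ this tends to $kM$, by \eqref{test}. By \eqref{monon}, its upper limit at $t=t_n$ is at most $kM$. By Lemma \ref{pos}, along a subsequence $U_n(t_n)$ decomposes with velocities $w_j$ at points $t_nw_j+o(t_n)$.

\emph{Step 2. The velocities have not changed.} Consider the signed measure
\[
\mathfrak m=\sum_j\gamma(w_j)\delta_{w_j}-\sum_j\gamma(v_j)\delta_{v_j}.
\]
By \eqref{test} and \eqref{monon}, $\int\phi(\omega\cdot v)\,d\mathfrak m\ge0$ for all $\omega$ and all admissible $\phi$. In particular $\mathfrak m$ annihilates affine functions. By approximation, the continuous function $\mathcal D(\omega,c)=\int(\omega\cdot v-c)_+\,d\mathfrak m$ is nonnegative. It vanishes for $|c|\ge r_0$. Furthermore,
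\[
\iint\phi_*''(c)\,\mathcal D(\omega,c)\,dc\,d\omega=\int\bar\phi\,d\mathfrak m=-\int\frac{d\mathfrak m}{\gamma}=k-k=0 .
\]
Hence $\mathcal D\equiv0$. Differentiating twice in $c$ shows that every one-dimensional projection of $\mathfrak m$ vanishes, so $\mathfrak m=0$. Since $|w_j-v_j|\le\e<d_0$ and $|v_i-v_j|\ge8d_0$ for $i\neq j$, we conclude that $w_j=v_j$. Thus \eqref{concl} holds at $t_n$ for large $n$ in the subsequence, a contradiction.
\end{proof}

\section{Proofs of the lemmas}

\begin{proof}[Proof of Lemma \ref{trap}]
Let $\eta>0$. By compactness, there is $\varrho\ge1$ such that every element of every $\cG(\sigma_j,v_j)$ has energy at most $\eta$ outside $B_\varrho$. Take $\e_0<1/\varrho$ small and $n$ large. At time $s'_n$, the energy outside the balls $B(a_{n,j},\varrho)$ is at most $C\eta$, and the integral of $b$ over the $j$th ball is within $C\eta$ of $4\pi\sigma_j$. By \eqref{speed}, the energy outside the balls $B(a_{n,j},\varrho+2)$ is at most $C\eta$ between $s_n'$ and $s_n$. Since $\partial_tb=\dv\mathbf j$ with $|\mathbf j|\le Ce$,
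\[
\Big|\int\chi_{\varrho+2}(x-a_{n,j})\,b_n(s_n,x)\,dx-4\pi\sigma_j\Big|\le C\eta .
\]
A weak limit inherits this bound, and it has energy at most $C\eta$ outside $B_{\varrho+2}$. Its charge is therefore within $C\eta$ of $\sigma_j$, with $C$ independent of $\eta$. For small $\eta$, integrality finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{pos}]
It suffices to argue along subsequences on which the quantities involved converge and $U_n(a_{n,j}+\cdot)$ has a weak limit $U^j$. The integrand of $J(U_n,X_n)-c_0E(U_n)$ is a nonnegative quadratic form in $\Psi_n$. Restrict it to the balls $B(a_{n,j},\varrho)$, use weak lower semicontinuity, and let $\varrho\to\infty$. This gives
\[
\lim J(U_n,X_n)-kM\ge\sum_j\big(E_{w_j}(U^j)-M\big)+c_0\Big(\lim E(U_n)-\sum_jE(U^j)\Big).
\]
Each term in the first sum is nonnegative by Lemma \ref{frame}. The last bracket bounds the limit of the exterior energy, again by lower semicontinuity. This proves (1).

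In case (2), all terms on the right vanish. By Lemma \ref{frame}, each $U^j$ is a translate of an element of $\cG(\sigma_j,w_j)$. No energy is lost in the limit, so $\Psi_n(a_{n,j}+\cdot)$ converges strongly in $L^2_{\rm loc}$. The fields $(A,\Phi)$ converge in $L^4_{\rm loc}$ by Rellich's theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{finite}]
We suppress the index $n$ and work on $0\le t\le\min(t_n,KL_n)$. Let
\[
\theta_j=\chi_{2d_0}\Big(\frac{x-\bar a_j(t)}{L+t}\Big),\qquad X=\Big(1-\sum_j\theta_j\Big)(1,0)+\sum_j\theta_j\,\gamma(v_j)(1,v_j).
\]
The $\theta_j$ have disjoint supports, so $X^0-|\vec X|\ge c_0>0$. Let $E_{\rm ext}(t)$ be the energy outside the balls $B(\bar a_j(t),2d_0(L+t))$, and let $J(t)=J(U(t),X(t))$. Since $T$ is divergence free, $|J'|\le CE_{\rm ext}/L$.

By \eqref{boot}, Lemma \ref{pos}(1) applies along every sequence of times. Hence $c_0E_{\rm ext}\le J-kM+o(1)$, uniformly in $t$. By \eqref{test}, $J(0)=kM+o(1)$. Gronwall's inequality now gives $J\le kM+o(1)$ and $E_{\rm ext}=o(1)$ uniformly. By Lemma \ref{pos}(2), along any sequence of times a subsequence decomposes with velocities $v_j$, at points $a_j'$ within bounded distance of $a_j(t)$.

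To locate these points, put $Y_j(t)=\int\theta_j\,(x-\bar a_j(t))\,e\,dx$. By \eqref{test},
\[
Y_j'=\int\theta_j(p-v_je)\,dx+O(E_{\rm ext})=o(1)
\]
along every sequence of times, and hence uniformly. Also by \eqref{test}, $Y_j(0)=o(L)$ and $Y_j=M\gamma(v_j)(a'_j-\bar a_j)+o(L)$. Thus $a'_j-\bar a_j=o(L)$. Every subsequence has a further subsequence with these properties, which proves the lemma.
\end{proof}

It remains to prove Lemma \ref{mono}. Fix a solution with $E\le E_*$ and a large time $\tau_0$. We first isolate the massless part of the field. Let
\[
\psi=\langle\hP,F\rangle\quad\text{if }\lambda>0,\qquad \psi=\big(\langle\hP,F\rangle,\langle\hP,Z\rangle\big)\quad\text{if }\lambda=0 .
\]
These forms are gauge invariant, and $|\psi|^2\le2e$. Since $\hP$ is orthogonal to $[\Phi,\cdot\,]$, equations \eqref{YMH} and \eqref{Bianchi} give
\begin{equation}\label{source}
\cP_0\psi=\mathsf s,\qquad|\mathsf s|\le Ce .
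\end{equation}
Let $T_\circ(\psi)$ be the stress-energy tensor of a Maxwell field, plus that of a massless scalar field if $\lambda=0$. Thus $T_\circ(\psi)(\n,\n)=q_\n(\psi)$, summed over the forms in $\psi$, and $T_\circ^{00}(\psi)=\frac12|\psi|^2$. This tensor is divergence free when $\cP_0\psi=0$.

System \eqref{source} consists of evolution equations $\partial_t\psi=\mathcal A\psi+O(e)$, with $\mathcal A$ skew-adjoint, and of constraints. The constraints prescribe the divergences of the electric and magnetic fields and, if $\lambda=0$, the curl of the spatial part of the $1$-form. Let $\Pi$ be the orthogonal projection in $L^2(\R^3)$ on the fields satisfying the homogeneous constraints. It is a Fourier multiplier and commutes with $\mathcal A$.

Fix a smooth $\Theta:[0,\infty)\to[0,\frac\pi2]$, equal to $0$ on $[0,1]$ and to $\frac\pi2$ on $[\frac32,\infty)$. For $\tau\ge\tau_0$ define spatial multipliers and a free wave by
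\[
\sL_\tau=\cos\Theta(\tau^{4/5}|\nabla_x|),\qquad\sH_\tau=\sin\Theta(\tau^{4/5}|\nabla_x|),\qquad
\psi_\tau(t)=\sL_\tau\exp\big((t-\tau_0)\mathcal A\big)\Pi\psi(\tau_0).
\]
Then $\cP_0\psi_\tau=0$, $\sL_\tau^2+\sH_\tau^2=1$ and $\sL_{2\tau}\sL_\tau=\sL_{2\tau}$. Both $\sL_\tau$ and $1-\sH_\tau$ are convolutions with Schwartz kernels at scale $\tau^{4/5}$. For a bounded Lipschitz function $\theta$, we have $\theta-\sL_\tau\theta\sL_\tau-\sH_\tau\theta\sH_\tau=[\theta,\sL_\tau]\sL_\tau+[\theta,\sH_\tau]\sH_\tau$. So for each constant quadratic form $q$,
\begin{equation}\label{IMS}
\Big|\int_{\R^3}\theta\,\big(q(u)-q(\sL_\tau u)-q(\sH_\tau u)\big)\Big|\le C\tau^{4/5}\|\nabla\theta\|_\infty\|u\|_2^2 .
\end{equation}

Fix a radial $\zeta\in C_c^\infty(\R^4)$, supported in the unit ball, with $\int\zeta^2=1$. Let $\rho_s=s^{-4}\zeta^2(\cdot/s)$, and let $\kappa_s$ be the normalized indicator function of the ball of radius $s$ in $\R^4$. We use the scales
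\[
R=\tau^{1/2000},\qquad r=R^2,\qquad\ell=\tau^{9/10},
\]
so that $R^{-1/2}=\tau^{-\beta}$. We write $\cO(\eta)$ for a quantity bounded in absolute value by a function, independent of $\n$, whose $L^1(\R^3)$ norm is at most $C\eta$ at every time $t\in[\tau/4,4\tau]$.

\begin{lemma}[Averaged stress]\label{stress}
Let $\tau\ge\tau_0$ and $S=T-T_\circ(\psi_\tau)$. There is an open set $\Omega\subset\R^{1+3}$ such that, for $|\n|\le2$,
\begin{align}
S(\n,\n)*\rho_\ell&\ge-C(\one_\Omega e)*\rho_\ell-\cO(\tau^{-\beta}),\label{Sa}\\
S^{00}*\rho_\ell&\ge\tfrac12(\one_\Omega e)*\rho_\ell-\cO(\tau^{-1/10}).\label{Sb}
\end{align}
For every $t_0$, the spatial projection of $\Omega\cap\{|t-t_0|\le2\ell\}$ is covered by at most $Cr^9$ balls of radius $6\ell$.
\end{lemma}

\begin{proof}
Write $\sL=\sL_\tau$, $\sH=\sH_\tau$ and $\widetilde\psi=\rho_R*\psi$.

\emph{Step 1. The set $\Omega$.} For $z\in\R^4$ let $\eta(z)=\|\Psi\|_{L^2(B(z,2r))}$. Call $z$ \emph{heavy} if $\eta(z)>(2r)^{-4}$, and let $\Omega$ be the $2r$-neighborhood of the heavy points. If $(t,x)\in\Omega$, then \eqref{speed} gives
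\[
\int_{B(x,8r)}e(t)\ge r^{-9}/C,\qquad\int_{B(x,3\ell)}e(t_0)\ge r^{-9}/C\quad\text{for }|t-t_0|\le2\ell .
\]
Taking maximal disjoint families of such balls proves the covering statement. It also shows that each time slice of $\Omega$ has measure at most $Cr^{12}$.

\emph{Step 2. High frequencies.} Let $z$ not be heavy, and put $\eta=\eta(z)$ and $\zeta_z=\zeta((\cdot-z)/r)$. Use the gauge of Lemma \ref{gauge} on $B(z,2r)$. Split the field into three forms on $\R^{1+4}$, with the masses indicated:
\[
\begin{array}{ll}
\cF_1=(F^1+iF^2)+(Z^1+iZ^2)\wedge dx^4,\qquad&\varkappa_1=m,\\[2pt]
\cF_2=F^3,&\varkappa_2=0,\\[2pt]
\cF_3=Z^3+i\vartheta\,dx^4,&\varkappa_3=\lambda m .
\end{array}
\]
Then $T(\n,\n)=\sum_jq_\n(\cF_j)$. When $(A,\Phi)$ is replaced by $(0,m\se_3)$ in their coefficients, equations \eqref{YMH} and \eqref{Bianchi} become exactly $\cP_{\varkappa_j}\cF_j=0$, $j=1,2,3$. Hence
\[
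|\cP_{\varkappa_j}\cF_j|\le C(|A|+|\varphi|)|\Psi| .
\]
Put $u_j=\zeta_z\cF_j$. Since $L^{4/3}(\R^4)\subset H^{-1}(\R^4)$,
\[
\|\cP_{\varkappa_j}u_j\|_{H^{-1}}\le C\eta/r+Cr^3\eta^2\le C\eta/r .
\]
If $\varkappa_j>0$, then \eqref{CC} gives $\int q_\n(u_j)\ge-C\eta^2/r$. If $\varkappa_j=0$, we use that convolution with $\rho_R$ has a symbol $\widehat\rho_R$ satisfying
\[
0\le1-|\widehat\rho_R(\xi)|^2\le C\min(1,R|\xi|)\le CR|\xi|(1+|\xi|)^{-1}.
\]
Lemma \ref{algebra} and Plancherel's theorem then give
\[
\int q_\n(u_j)-\int q_\n(\rho_R*u_j)\ge-CR\,\|u_j\|_2\|\cP_0u_j\|_{H^{-1}}\ge-C\eta^2/R .
\]
Let $\cF_\circ$ be the collection of those $\cF_j$ with $\varkappa_j=0$. Since $|\hP-\se_3|\le C|\varphi|$, we have $|\cF_\circ-\psi|\le C|\varphi||\Psi|$. By Young's inequality and the bound $|\nabla\zeta_z|\le C/r$,
\[
\|\rho_R*(\zeta_z\cF_\circ)-\zeta_z\widetilde\psi\|_2\le C\|\varphi\|_{L^4(B(z,2r))}\,\eta+C\eta R/r\le C\eta/R .
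\]
Altogether,
\[
\int\zeta_z^2\,\big(T-T_\circ(\widetilde\psi)\big)(\n,\n)\ge-C\eta(z)^2/R .
\]
If $z$ is heavy, the left side is trivially at least $-C\eta(z)^2$. Dividing by $r^4$, we obtain at every point
\[
\big(T-T_\circ(\widetilde\psi)\big)(\n,\n)*\rho_r\ge-CR^{-1}e*\kappa_{2r}-C(\one_\Omega e)*\kappa_{2r}.
\]
Convolve with $\rho_\ell$. Both $\rho_r*\rho_\ell$ and $\kappa_{2r}*\rho_\ell$ are within $Cr/\ell$ of $\rho_\ell$ in $L^1(\R^4)$, so
\begin{equation}\label{high}
\big(T-T_\circ(\widetilde\psi)\big)(\n,\n)*\rho_\ell\ge-C(\one_\Omega e)*\rho_\ell-\cO(R^{-1}).
\end{equation}

\emph{Step 3. Low frequencies.} By \eqref{source}, $\|\mathsf s(t)\|_1\le C$. The constraints bound the spatial Fourier transform of $(1-\Pi)\psi$ by $C/|\vec\xi\,|$, so $\|\sL(1-\Pi)\psi\|_2\le C\tau^{-2/5}$. Since $\|\sL\|_{L^1\to L^2}\le C\tau^{-6/5}$, Duhamel's formula for $\sL\Pi\psi$ gives
\begin{equation}\label{low}
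\|\sL\psi(t)-\psi_\tau(t)\|_2\le C\tau^{-1/5}\qquad(0\le t\le5\tau).
\end{equation}
Also $\|\partial_{t,x}\psi_\tau\|_2\le C\tau^{-4/5}$, so the same bound holds for $\sL\widetilde\psi-\psi_\tau$ when $R\le t\le5\tau-R$. By duality, \eqref{IMS} implies, for $u$ bounded in $L^\infty_tL^2_x$,
\begin{equation}\label{IMS2}
T_\circ(u)*\rho_\ell=\big(T_\circ(\sL u)+T_\circ(\sH u)\big)*\rho_\ell+\cO(\tau^{-1/10}).
\end{equation}
Taking $u=\widetilde\psi$, we get
\begin{equation}\label{split}
T_\circ(\widetilde\psi)*\rho_\ell=\big(T_\circ(\psi_\tau)+T_\circ(\sH\widetilde\psi)\big)*\rho_\ell+\cO(\tau^{-1/10}).
\end{equation}

\emph{Step 4. Intermediate frequencies.} Let $u=\sH\widetilde\psi$. Componentwise, write $u=\dv_xu'$ and $\cP_0u=\dv_xu''$, where $u'=\nabla\Delta^{-1}u$ and $u''=\nabla\Delta^{-1}\sH(\rho_R*\mathsf s)$. At every time,
\[
\|u'\|_2\le C\tau^{4/5},\qquad\|u''\|_2\le C\|\rho_R*\mathsf s\|_{6/5}\le CR^{-1/2}.
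\]
Now let $\zeta_z=\zeta((\cdot-z)/\ell)$ and $B=B(z,\ell)\subset\R^4$. Test $\cP_0(\zeta_zu)$ against $\theta\in C_c^\infty(\R^4)$ and integrate by parts once. Since $\|\theta\|_{L^2(B)}\le C\ell\|\nabla\theta\|_2$, we find
\[
\|\cP_0(\zeta_zu)\|_{\dot H^{-1}(\R^4)}\le C\big(\|u''\|_{L^2(B)}+\ell^{-1}\|u'\|_{L^2(B)}\big).
\]
By \eqref{CC} and the Cauchy--Schwarz inequality,
\[
T_\circ(u)(\n,\n)*\rho_\ell\ge-C\big(|u|^2*\kappa_\ell\big)^{1/2}\big((|u''|^2+\ell^{-2}|u'|^2)*\kappa_\ell\big)^{1/2}=-\cO(R^{-1/2}).
\]
Together with \eqref{high} and \eqref{split}, this proves \eqref{Sa}.

\emph{Step 5. The energy density.} By \eqref{low}, and by \eqref{IMS2} with $u=\psi$,
\[
S^{00}*\rho_\ell=\big(e-\tfrac12|\psi|^2+\tfrac12|\sH\psi|^2\big)*\rho_\ell+\cO(\tau^{-1/10}).
\]
The expression in parentheses is nonnegative. It is also at least $\frac12e-C\tau^{-12/5}$, because $|\sH\psi|^2\ge\frac12|\psi|^2-|(1-\sH)\psi|^2$ and $\|(1-\sH)\psi\|_\infty\le C\tau^{-6/5}$. Use the second bound on $\Omega$ and the first outside $\Omega$. The time slices of $\Omega$ have measure at most $Cr^{12}$, so \eqref{Sb} follows.
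\end{proof}

\begin{proof}[Proof of Lemma \ref{mono}]
Let $G(t,x)=t\phi(\omega\cdot x/t)$. Its gradient is bounded, and its Hessian is $t^{-1}\phi''(c)\,\n_c\otimes\n_c$, where $c=\omega\cdot x/t$ and $\n_c=(-c,\omega)$. For a symmetric divergence free tensor $S$ that is bounded in $L^\infty_tL^1_x$, put $I[S]=\int S^{0\mu}\partial_\mu G\,dx$. Then $I_{\omega,\phi}=I[T]$, and
\begin{equation}\label{Ider}
I[S]'(t)=\frac1t\int\phi''(c)\,S(\n_c,\n_c)\,dx=O(1/t).
\end{equation}
In Steps 1--3 we fix $\tau\ge\tau_0$ and $S=T-T_\circ(\psi_\tau)$, and we prove that
\begin{equation}\label{stage}
I[S](t)\ge I[S](\tau)-C\tau^{-\beta}\qquad(\tau\le t\le2\tau).
\end{equation}
All times in these steps lie in $[\tau/2,3\tau]$.

\emph{Step 1. The stress potential.} Let $\bar S=S*\rho_\ell*\rho_\ell$. By \eqref{Ider} and the bound on the Hessian of $G$, we have $I[\bar S]=I[S]+O(\ell/\tau)$. Integrate the components $\bar S^{00}$, $\bar S^{0i}\omega_i$ and $\bar S^{ij}\omega_i\omega_j$ over the plane $\omega\cdot x=y$. This gives smooth bounded functions $\Sigma^{00},\Sigma^{01},\Sigma^{11}$ of $(t,y)$, which form a divergence free tensor. So there is a Lipschitz function $W(t,y)$ with
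\[
W_y=-\int_y^\infty\Sigma^{00},\quad W_t=\int_y^\infty\Sigma^{01},\qquad W_{yy}=\Sigma^{00},\quad W_{ty}=-\Sigma^{01},\quad W_{tt}=\Sigma^{11}.
\]
The derivative $(\partial_t+c\partial_y)^2W$ is the integral of $\bar S(\n_c,\n_c)$ over the plane. Hence
\[
f(t)=\int\phi''(c)\,W(t,ct)\,dc\qquad\text{satisfies}\qquad f''=I[\bar S]'=O(1/\tau).
\]
Let $h(t,y)\ge0$ be the integral of $(\one_\Omega e)*\rho_\ell*\rho_\ell$ over the plane. If a function is $\cO(\eta)$, the plane integrals of its convolution with $\rho_\ell$ are at most $C\eta$ in $L^1_y$ and at most $C\eta/\ell$ in $L^\infty_y$. So Lemma \ref{stress} provides $h_1(t,y)\ge0$ such that, for $|c|\le1$,
\begin{equation}\label{W}
(\partial_t+c\partial_y)^2W\ge-Ch-h_1,\qquad W_{yy}\ge\tfrac12h-C/\tau,
\end{equation}
and, at each time,
\begin{equation}\label{h}
\int h_1\,dy\le C\tau^{-\beta},\qquad\big|\{y:h>0\}\big|\le Cr^9\ell\le C\tau^{0.91}.
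\end{equation}

\emph{Step 2. Sup-convolution.} The term $h$ need not be small in $L^1_y$. However, by \eqref{W} it can be large only where $W_{yy}$ is large, and a parabola of small opening cannot touch $W$ from above at such a point. Let $\Lambda=\tau^{-0.95}$ and
\[
W^*(t,y)=\max_{y'}\Big(W(t,y')-\frac\Lambda2(y'-y)^2\Big),\qquad f^*(t)=\int\phi''(c)\,W^*(t,ct)\,dc .
\]
Since $|W_y|\le C$, we have $|f^*-f|\le C/\Lambda$. Fix $t$, and let $y'(y)$ be the largest maximizer, which is a nondecreasing function of $y$. Then
\[
y=y'-\Lambda^{-1}W_y(t,y'),\qquad y'\in\mathcal C:=\{W_{yy}(t,\cdot)\le\Lambda\}.
\]
By \eqref{W}, on $\mathcal C$ we have $h\le C\Lambda$ and $0\le1-\Lambda^{-1}W_{yy}\le2$. The area formula for the map $y'\mapsto y'-\Lambda^{-1}W_y(t,y')$, together with \eqref{h}, gives
\begin{equation}\label{area}
\int(Ch+h_1)(t,y'(y))\,dy\le2\int_{\mathcal C}(Ch+h_1)\,dy'\le C\Lambda\tau^{0.91}+C\tau^{-\beta}\le C\tau^{-\beta}.
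\end{equation}

Let $y=ct$ and $y'=y'(y)$. For small $s$,
\[
W^*(t+s,y+cs)\ge W(t+s,y'+cs)-\frac\Lambda2(y'-y)^2,
\]
with equality at $s=0$. So the second difference quotients of $W^*$ at $(t,y)$ in the direction $(1,c)$ are at least those of $W$ at $(t,y')$, and the latter are uniformly bounded. Fatou's lemma, \eqref{W} and \eqref{area} yield
\[
\liminf_{s\to0}\frac{f^*(t+s)+f^*(t-s)-2f^*(t)}{s^2}\ge-\int\phi''(c)\,(Ch+h_1)(t,y'(ct))\,dc\ge-C\tau^{-1-\beta}.
\]
This holds at every $t$, and $f^*$ is continuous. Therefore $f^*+C\tau^{-1-\beta}t^2$ is convex.

\emph{Step 3. Comparison of slopes.} Take $s=\tau^{0.98}$. Since $|f''|\le C/\tau$ and $|f^*-f|\le C\tau^{0.95}$,
\[
f'(t)=\frac{f^*(t+s)-f^*(t)}s+O(\tau^{-0.02}).
\]
The convexity just proved gives $f'(t)\ge f'(\tau)-C\tau^{-\beta}$ for $\tau\le t\le2\tau$. The function $f'-I[\bar S]$ is constant, so \eqref{stage} follows.

\emph{Step 4. Summation.} Put $I_\tau=I[T_\circ(\psi_\tau)]$ and $\mathcal E_\tau=\|\psi_\tau(t)\|_2^2$, which is independent of $t$. Then $|I_\tau|\le C\mathcal E_\tau$. We have $\sL_{2\tau}\psi_\tau=\psi_{2\tau}$ and $\|\sH_{2\tau}\psi_\tau\|_2^2=\mathcal E_\tau-\mathcal E_{2\tau}$. Applying \eqref{IMS} with $2\tau$ in place of $\tau$ and $\theta=\partial_\mu G(2\tau,\cdot)$, we obtain
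\[
|I_\tau(2\tau)-I_{2\tau}(2\tau)|\le C(\mathcal E_\tau-\mathcal E_{2\tau})+C\tau^{-1/5}.
\]
Now sum \eqref{stage} over $\tau=\tau_0,2\tau_0,4\tau_0,\dots$. The contributions of the free waves telescope, and for all $t\ge\tau_0$,
\[
I[T](t)\ge I[T](\tau_0)-C\tau_0^{-\beta}-C\mathcal E_{\tau_0}.
\]
Finally, split $\psi(\tau_0)$ into its parts inside and outside $\Omega_0$. This gives
\[
\mathcal E_{\tau_0}\le\|\sL_{\tau_0}\psi(\tau_0)\|_2^2\le C\tau_0^{-12/5}|\Omega_0|+C\int_{\R^3\setminus\Omega_0}e(\tau_0)\,dx .
\]
Since $|\Omega_0|\le\tau_0^2$, the lemma follows.
\end{proof}

\end{document}
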